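\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\syn}{syn}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{\textbf{Two-Server Private Proximity Retrieval and Private Computation in Almost Linear Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{private proximity retrieval} a user wants the indices of the records that lie within distance $r$ of a secret word. For $M$ records of polylogarithmic length and any radius, we show that two non-colluding servers suffice for perfect privacy, with upload $M^{o(1)}$, server time $M^{1+o(1)}$, and download $\ell M^{o(1)}$, where $\ell$ bounds the number of matches. A third server lowers the download to $3\ell\lceil\log_2(M+1)\rceil$ bits. The schemes have one round and no error, and they need no preprocessing and no computational assumption. They apply to the Hamming metric and to every other predicate computable in logarithmic space.

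These results follow from a general theorem on private computation. Two servers can privately evaluate any branching program of length $T$ and width $W$ on $n$ secret bits in time $(2nW)^{T^{o(1)}}$, so that one pair of queries serves all programs and the answers for different programs can be added. Earlier information-theoretic schemes with a fixed number of servers take time exponential in $T$ or in $n$ for this task. As a further consequence, three parties with correlated randomness, one of which may be corrupted, can evaluate a layered circuit of size $s$ in time $s^{1+o(1)}$ with communication $s/(\log\log s)^{2-o(1)}$ apart from inputs and outputs.
\end{abstract}

\section{Introduction}

A private search protocol has to meet three demands. The servers should learn nothing about the query, the messages should be much shorter than the database, and a server should not work much longer than it takes to read the database. This paper shows that two servers can meet all three, unconditionally, for proximity searching and for a large class of other searches.

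\subsection{Private Information Retrieval, Private Computation, and Proximity Searching}

\emph{Private information retrieval} (PIR)~\cite{CGKS} treats the simplest query, which asks for one entry by its index. It extends to keywords and to other searches that have a fast data structure~\cite{CGN}. No such structure of polynomial size is known for exact proximity searching in high dimension. The capacity of \emph{private computation} and of private search was studied in~\cite{SJ,CWJ}. These works minimize the download, and their queries are at least as long as the list of possible requests, which here is exponential in the record length.

\emph{Private proximity retrieval} (PPR) was introduced by Etzion, Gnilke, Karpuk, Yaakobi, and Zhang~\cite{EGKYZ}, and developed by Zhang, Yaakobi, and Etzion~\cite{ZYE}. In their scheme for words of length $L$, each server performs one range search around a point at distance $\sigma L$ from the user's word. The privacy is partial, and at least $2(1-\sigma)^{-(r+1)}$ servers are needed. They raised the problem of how privacy trades against the radius, the number of servers, and the complexity.

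Three general methods give full privacy with sublinear communication.
\begin{itemize}
\item \emph{Many servers.} Interpolation evaluates a polynomial of degree $T$ efficiently with $T+1$ servers~\cite{BF}. Barkol and Ishai~\cite{BI} built on this to obtain private search with polylogarithmically many servers. With a fixed number of servers, the cost of interpolation is exponential in the degree~\cite{WY}.
\item \emph{Computational assumptions.} Boyle, Gilboa, and Ishai~\cite{BGI} evaluate branching programs with two servers under the decisional Diffie--Hellman assumption.
\item \emph{Exponential work.} The servers can tabulate the results of all $2^L$ searches and run a two-server PIR scheme on the table. Improving on Dvir and Gopi~\cite{DG}, a recent theorem of Ball, Podolskii, and Prior~\cite{BPP} gives communication $L^{O(\log L)}$ per retrieved bit. The running time is $2^{O(L)}$, and they ask for which functions their construction can be made efficient.
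\end{itemize}
For records of length $L=\log^cM$ with $c>1$, the last method takes superpolynomial time. We know of no earlier information-theoretic scheme, with any fixed number of servers, that performs exact Hamming range search for all $c$ with sublinear communication and polynomial time.

\subsection{Private Proximity Retrieval with Two Servers}

Our main result, Theorem~\ref{thm:main}, is a perfectly private two-server scheme that evaluates any branching program of length $T$ and width $W$ on $n$ bits in time
\[
(2nW)^{K(T)},\qquad K(T)=2^{O(\sqrt{\log T\log\log T})}=T^{o(1)} .
\]
The user decodes by a linear map that does not depend on the program. Hence the servers can run one program per record and compress the $M$ answers before sending them. In cryptographic terms this is an information-theoretic homomorphic secret sharing scheme for branching programs. With three servers, each answer is one bit and the three bits sum to the output.

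For PPR we obtain upload $M^{o(1)}$ and server time $M^{1+o(1)}$ for every radius and every polylogarithmic record length (Corollary~\ref{cor:hamming}). The number of servers is the least possible, and so is the exponent of the time. The same holds for all predicates computable in polylogarithmic time and in space $\log^{1-\epsilon}M$ (Corollary~\ref{cor:metrics}). The theorem also takes secure computation of layered circuits below the communication $s/\log\log s$ of Couteau~\cite{Cou}, in the case of three parties and one corruption (Corollary~\ref{cor:mpc}).

The outline of the scheme is taken from~\cite{BPP}. The input is masked, the queries consist of layers each of which masks the earlier ones, and the function is written as a part known to one server plus a correction of low degree known to the other. That paper also discovered that the Boolean range of hidden values lets the degree drop by a constant factor in one stage. Its reduction goes through all $2^n$ Fourier coefficients of the function. Ours works on the program and never expands the function. It rests on two identities, one from a spread of subspaces and one from majority voting, and on a recursion in which the values of whole subprograms take the role of variables. The proof is self-contained. The price is that our communication, though subexponential, is larger than that of~\cite{BPP}.

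\subsection{Paper Organization}

Section~\ref{sec:scheme} gives the definitions, states the main theorem, and constructs the queries. Section~\ref{sec:answers} constructs the answers, proves the theorem, and derives the PPR schemes. Section~\ref{sec:other} treats other metrics and layered circuits, and Section~\ref{sec:conclude} lists open problems.

\section{Private Computation Schemes and Basic Properties}
\label{sec:scheme}

\subsection{Basic Definitions}

Logarithms are to base 2 and $[n]=\{1,\ldots,n\}$. For $u\in\F_2^n$ and $S\subseteq[n]$ we write $u^S=\prod_{i\in S}u_i$. There are at most $(n+1)^s$ sets $S\subseteq[n]$ with $|S|\le s$.

Every server stores the records $x_1,\ldots,x_M$, which are points of a metric space with distance $d$, written as strings of $L$ bits. The user has a point $x$ and wants
\[
I(x,r)=\{m\in[M] : d(x,x_m)\le r\}.
\]
As in~\cite{ZYE}, the user sends one query to each server and gets one answer from each, and the servers do not communicate. We assume nothing about the distribution of the records.

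\begin{definition}
A scheme has \textbf{perfect privacy} if the distribution of each query does not depend on $x$. A PPR scheme has \textbf{list size} $\ell$ if the user recovers $I(x,r)$ with probability one whenever $|I(x,r)|\le\ell$.
\end{definition}

Perfect privacy gives the value 1 in the privacy measure of~\cite{ZYE}. Some bound on the number of matches is necessary for sublinear download, since $I(x,r)$ may be any subset of $[M]$.

\begin{definition}
A \textbf{program} of length $T$ and width $W$ on $n$ bits is a sequence $\Pi=(\Pi_1,\ldots,\Pi_T)$ of $W\times W$ matrices whose entries are affine functions from $\F_2^n$ to $\F_2$. It computes $f_\Pi(x)$, the top left entry of $\Pi_1(x)\cdots\Pi_T(x)$.
\end{definition}

These are the algebraic branching programs over $\F_2$. A deterministic branching program is a special case. We take its transition matrices, with the initial state first, and append a constant matrix whose first column marks the accepting states.

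\begin{example}
\label{ex:hamming}
Fix $y\in\F_2^L$ and $r\le L$, and index rows and columns by $0,\ldots,r$. For $i\in[L]$, let $\Pi_i$ have $1+x_i+y_i$ on the diagonal, $x_i+y_i$ just above it, and zeros elsewhere. Let $\Pi_{L+1}$ be the all-ones matrix. The top row of $\Pi_1\cdots\Pi_L$ has a single one, in position $d_H(x,y)$, if this Hamming distance is at most $r$, and it is zero otherwise. Thus a program of length $L+1$ and width $r+1$ tests whether $d_H(x,y)\le r$.
\end{example}

\subsection{A Simple Scheme for Hamming Space}

If a large download is allowed, perfect privacy is easy. For fixed $y$, the distance $d_H(x,y)=\sum_iy_i+\sum_i(1-2y_i)x_i$ is affine in $x$ over the integers. The user can send additive shares of $x$ modulo $L+1$ to two servers and receive additive shares of all $M$ distances.

This folklore scheme downloads $2M\lceil\log(L+1)\rceil$ bits even when there is only one match. The indicator vector of $I(x,r)$ is sparse and could be compressed by a linear map, but the servers hold shares of the distances and not of this vector. What is missing is a way to apply a function of high degree to shared data.

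\subsection{A General Scheme and Some Basic Properties}

For $T\ge4$ let $K(T)=2^{c_0\sqrt{\log T\log\log T}}$, where $c_0$ is a sufficiently large absolute constant.

\begin{theorem}
\label{thm:main}
For all $n\ge1$ and $T\ge4$ there is a two-server scheme with the following properties.
\begin{enumerate}
\item From $x\in\F_2^n$ the user generates two queries and a private binary vector $\lambda$ in time $(2n)^{K(T)}$. Each query is a uniformly distributed string of fixed length.
\item From its query and any program $\Pi$ of length at most $T$ and width $W$, each server computes an answer in deterministic time $(2nW)^{K(T)}$. The first answer $A_1$ is a bit, and the second answer $A_2$ is a vector of the same length as $\lambda$.
\item With probability one, $f_\Pi(x)=A_1+\langle\lambda,A_2\rangle$ for every such $\Pi$.
\end{enumerate}
There is also a three-server scheme, with uniformly distributed queries and the same time bounds, whose answers are three bits with sum $f_\Pi(x)$.
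\end{theorem}

The construction has two integer parameters $a,h\ge1$, which are chosen in Section~\ref{sec:analysis}. Put
\begin{equation}
\label{eq:param}
k=2^a,\qquad D=5(a+2)^h,\qquad e=(a+1)D,\qquad \cS=\{S\subseteq[n] : 2e<|S|\le2ek\}.
\end{equation}
Let $\K$ be the field with $2^e$ elements. We write its elements as $e$ bits in a basis containing $1$, and let $\pi:\K\to\F_2$ be the coordinate of $1$. Thus $\pi$ is $\F_2$-linear and is the identity on $\F_2$.

\begin{lemma}
\label{lem:spread}
For each $S\in\cS$ there are polynomials $\psi_{S,t}(u)$ over $\F_2$, indexed by $t\in\K^*$ and of degree at most $\lceil|S|/2\rceil$, with the following property. If $u^S=1$ then all of them equal $1$ at $u$, and if $u^S=0$ then at most one of them does.
\end{lemma}

\begin{IEEEproof}
Let $b=\lfloor|S|/2\rfloor$, so that $b\ge e$. Identify $2b$ of the coordinates of $\F_2^S$ with $\F_{2^b}\times\F_{2^b}$, and set the remaining coordinate, if there is one, to zero. Choose distinct slopes $\xi_t\in\F_{2^b}$ for $t\in\K^*$, and let $V_t=\{(y,\xi_ty):y\in\F_{2^b}\}$. These members of the Desarguesian spread have codimension $\lceil|S|/2\rceil$ in $\F_2^S$, and any two of them meet only in zero. Let $\psi_{S,t}(u)$ be the indicator of $(1+u_i)_{i\in S}\in V_t$. It is a product of $\lceil|S|/2\rceil$ affine functions. The vector $(1+u_i)_{i\in S}$ is zero exactly when $u^S=1$, which proves the claim.
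\end{IEEEproof}

If $u^S=0$ and some $\psi_{S,t}(u)$ equals $1$, let $t_S(u)$ be this $t$. In all other cases let $t_S(u)=1$.

A \emph{key} is a binary string $q=(q_0,q_1,\ldots,q_D)$ of the following format. The block $q_0$ lies in $\F_2^n$. Let $q_{<j}$ be the concatenation of the blocks before $q_j$, and let $B_j$ be its length in bits. For $j\ge1$, the block $q_j$ consists of one vector $\beta_{j,S}\in\K^{B_j}$ for each $S\in\cS$. A key therefore has $n(1+e|\cS|)^D$ bits. Two keys $q,q'$ are \emph{coupled at} $u\in\F_2^n$ if
\begin{equation}
\label{eq:couple}
q_{<j}+t_S(u)\,\beta_{j,S}=q'_{<j}+t_S(u)\,\beta'_{j,S}\qquad\text{for all } j\in[D],\ S\in\cS .
\end{equation}
This is an equality in $\K^{B_j}$, in which each bit of $q_{<j}$ and $q'_{<j}$ is regarded as an element of $\K$.

Since $t_S(u)\ne0$, equation~\eqref{eq:couple} can be solved for $q'_1,q'_2,\ldots$ in turn once $q$ and $q'_0$ are given. The same holds with $q$ and $q'$ exchanged. Hence, for any $u$ and $\alpha$, coupling at $u$ is a bijection between the keys with first block $\alpha$ and the keys with first block $0$.

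\medskip
\noindent{\bf Construction 1 (The queries):}

The user picks a uniformly random key $q$ and sets $u=x+q_0$. Let $q'$ be the key with $q'_0=0$ that is coupled to $q$ at $u$. The first server receives $(u,q'_1,\ldots,q'_D)$, and the second server receives $q$.

\begin{proposition}
\label{prop:privacy}
For every $x$, each query of Construction~1 is uniformly distributed.
\end{proposition}

\begin{IEEEproof}
This is clear for the second query. The vector $u$ is uniform because $q_0$ is. Given $q_0$, and hence $u$, the string $(q'_1,\ldots,q'_D)$ is the image of the uniform string $(q_1,\ldots,q_D)$ under a bijection.
\end{IEEEproof}

From here on privacy plays no role, and we only prove identities between functions.

\begin{definition}
An $\F_2$-valued function $F(q,u)$ is \textbf{common} if $F(q,u)=F(q',u)$ whenever $q$ and $q'$ are coupled at $u$. We write $F\equiv G$ if $F+G$ is common.
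\end{definition}

The common functions form a ring that contains every function of $u$ alone. Congruences can therefore be added, and they can be multiplied by a common function. They cannot in general be multiplied by each other. Our goal is to find, efficiently, a function of low degree in $u$ that is congruent to $f_\Pi(u+q_0)$.

\section{Computing the Answers}
\label{sec:answers}

Fix the width $W$. Let $\nu=(n+1)^{2ek}$ and $Y=(\nu W^k)^{c_1}$, where $c_1$ is a sufficiently large absolute constant. Note that $2^e$, $2^k$, and $|\cS|$ are at most $\nu$. One parameter will track the variables, the degree, and the complexity of everything we construct.

\begin{definition}
For $0\le j\le D$, a \textbf{coefficient of level $j$} is a polynomial over $\F_2$ in the bits of $q_0,\ldots,q_j$, of degree at most $(2k)^j$, given by an arithmetic circuit of fan-in two with at most $Y^{j+1}$ nodes, inputs included. A \textbf{form} of level $j$ and degree at most $s$ is an expression
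\[
Q(q,u)=\sum_{|S|\le s}P_S(q)\,u^S,
\]
given by the list of its coefficients $P_S$, all of level $j$. A form is \textbf{short} if its degree is at most $2e$.
\end{definition}

Coefficients are formal polynomials, so they can also be evaluated over $\K$. Forms are multiplied by the rule $u^Su^{S'}=u^{S\cup S'}$. The choice of $Y$ gives the following closure rule for $j<D$.
\begin{itemize}
\item[$(\ast)$] A sum of at most $\nu^4W^k$ products, each of at most $2k$ coefficients of level $j$, is a coefficient of level $j+1$.
\end{itemize}
In particular, a coefficient of level $j$ also has every higher level.

\subsection{Halving the Degree of a Form}

The first lemma interpolates along a line, as in~\cite{BF}. Lemma~\ref{lem:spread} arranges that either all the nonzero points of the line are summed, or at most one point is used, and that point is shared by the two keys.

\begin{lemma}
\label{lem:halve}
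Let $2e\le s\le ek$, and let $Q$ be a form of level $j<D$ and degree at most $2s$. Then one can construct a form $Q'\equiv Q$ of level $j+1$ and degree at most $s$.
\end{lemma}

\begin{IEEEproof}
Consider a term $Pu^S$ of $Q$ with $s<|S|\le2s$, so that $S\in\cS$. For a key $q$ define
\[
p_q(t)=P(q_{<j+1}+t\,\beta_{j+1,S}).
\]
This is a polynomial in $t$ over $\K$. By~\eqref{eq:param}, its degree is at most $(2k)^{D-1}=2^{e-a-1}\le2^e-2$. Since $\sum_{t\in\K}t^i=0$ for $0\le i\le2^e-2$, we have
\begin{equation}
\label{eq:interp}
\sum_{t\in\K^*}p_q(t)=p_q(0)=P(q).
\end{equation}
Let
\[
R_S(q,u)=\sum_{t\in\K^*}\psi_{S,t}(u)\,\pi(p_q(t)).
\]
If $u^S=1$, then $Pu^S+R_S=0$ by Lemma~\ref{lem:spread} and~\eqref{eq:interp}. If $u^S=0$, then $Pu^S+R_S=\psi_{S,t}(u)\pi(p_q(t))$ with $t=t_S(u)$. For this $t$, equation~\eqref{eq:couple} gives $p_q(t)=p_{q'}(t)$ whenever $q'$ is coupled to $q$ at $u$. Thus $Pu^S\equiv R_S$.

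Let $Q'$ be obtained from $Q$ by replacing every such term by $R_S$. Its degree in $u$ is at most $s$. For fixed $t$, the function $\pi(p_q(t))$ is a polynomial of degree at most $\deg P$ in the bits of $q_0,\ldots,q_{j+1}$. To compute it, we run the circuit of $P$ over $\K$, replacing each input and each gate by $O(e^3)$ nodes that act on the $e$ coordinates. Every coefficient of $Q'$ is a sum of at most $2^e\nu$ such polynomials and at most one coefficient of $Q$. Hence it has level $j+1$.
\end{IEEEproof}

\subsection{Halving a Product of Common Functions}

Lemma~\ref{lem:halve} needs a separate part of the key for every monomial, so it is affordable only in small degree. The second lemma removes factors of arbitrarily large degree. It is a counterpart of the flat polynomials of~\cite{BPP}. For indexed functions we write $C_U=\prod_{l\in U}C_l$, and likewise $E_U$ and $R_U$.

\begin{lemma}
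\label{lem:majority}
Let $U$ be a nonempty finite set and let $P$ be an $\F_2$-valued function. For $l\in U$, let $C_l$ be common and let $E_l\equiv PC_l$. Then
\begin{equation}
\label{eq:majority}
P\,C_U\equiv\sum_{U'\subseteq U,\ |U'|\le|U|/2}(\kappa_{U'}+\kappa'_{U'}P)\,C_{U'}E_{U\setminus U'},
\end{equation}
where the constants $\kappa_{U'},\kappa'_{U'}\in\F_2$ depend only on $U$ and $U'$ and can be computed in time $2^{O(|U|)}$.
\end{lemma}

\begin{IEEEproof}
The functions $v_l=PC_l+E_l$ are common. Hence so is
\[
H_J=\prod_{l\in J}v_l\prod_{l\in U\setminus J}(C_l+v_l)
\]
for every $J\subseteq U$, and so is $H=\sum_{|J|>|U|/2}H_J$. Note that $\sum_{J\subseteq U}H_J=C_U$. We claim that
\[
PC_U+H=(1+P)\sum_{|J|>|U|/2}E_J\prod_{l\in U\setminus J}(C_l+E_l)
\;+\;P\sum_{|J|\le|U|/2}E_{U\setminus J}\prod_{l\in J}(C_l+E_l).
\]
Where $P=0$ we have $v_l=E_l$, and both sides equal $H$. Where $P=1$ we have $C_l+v_l=E_l$, and both sides equal $\sum_{|J|\le|U|/2}H_J$. After the products on the right are expanded, each term is $P$ or $1+P$ times some $C_{U'}E_{U\setminus U'}$ with $|U'|\le|U|/2$.
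\end{IEEEproof}

\begin{example}
For $U=\{1,2\}$ we have $H=v_1v_2$, and the lemma reads $PC_1C_2\equiv P(C_1E_2+E_1C_2)+E_1E_2$. The term $C_1C_2$ cancels because $P^2=P$.
\end{example}

\subsection{Reduction of a Matrix Product}

Define $D_0=0$ and
\begin{equation}
\label{eq:depth}
D_i=(a+2)D_{i-1}+4a+5 .
\end{equation}
Then $D_i+5\le(a+2)(D_{i-1}+5)$, and hence $D_h\le D$.

\medskip
\noindent{\bf Construction 2 (The procedure $\mathsf{Reduce}_i$):}

The input is a sequence of $k^i$ matrices of size $W\times W$ whose entries are short forms. The output is one matrix of short forms. For $i=0$ the output is the input. For $i\ge1$ there are four steps.

\begin{enumerate}
\item Cut the sequence into $k$ consecutive segments of length $k^{i-1}$. Let $G^{(l)}$ be the product of the matrices in segment $l$, and let $R^{(l)}$ be the output of $\mathsf{Reduce}_{i-1}$ on this segment.

\item Steps 2 and 3 are performed for each $(w_0,\ldots,w_k)\in[W]^{k+1}$. Let $G_l$ and $R_l$ be the $(w_{l-1},w_l)$ entries of $G^{(l)}$ and $R^{(l)}$, and let $C_l=G_l+R_l$. For each $U\subseteq[k]$ compute the form $Q_U=R_{[k]\setminus U}$. With $b=k$ we then have
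\begin{equation}
\label{eq:invariant}
G_1\cdots G_k\equiv\sum_{U\subseteq[k],\ |U|\le b}C_U\,Q_U,\qquad \deg Q_U\le2e(k-|U|).
\end{equation}

\item Repeat the following round $a+1$ times. For each nonempty $U$ in~\eqref{eq:invariant} and each term $Pu^S$ of $Q_U$, do the following.
\begin{enumerate}
\item For each $l\in U$, multiply the first matrix of segment $l$ by $P$, and run $\mathsf{Reduce}_{i-1}$ on the modified segment. Let $E_l$ be the $(w_{l-1},w_l)$ entry of the output plus $PR_l$.
\item Replace $u^SPC_U$ by $u^S$ times the right side of~\eqref{eq:majority}.
\end{enumerate}
At the end of the round, collect the multiples of each $C_{U'}$ into a new form $Q_{U'}$, keeping the old $Q_\emptyset$ as a summand of the new one, and replace $b$ by $\lfloor b/2\rfloor$.

\item For each pair $(w_0,w_k)$, add the final forms $Q_\emptyset$ over all $w_1,\ldots,w_{k-1}$. Apply Lemma~\ref{lem:halve} to the sum $a$ times, with $s=ek,ek/2,\ldots,2e$. The result is the $(w_0,w_k)$ entry of the output.
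\end{enumerate}

The functions $G_l$ and $C_l$ have large degree and are never expanded. The procedure stores only the forms $R_l$, $E_l$, and $Q_U$.

\begin{theorem}
\label{thm:reduce}
Let $0\le i\le h$, and let the input forms have level $j$ with $j+D_i\le D$. Then $\mathsf{Reduce}_i$ outputs a matrix of short forms of level $j+D_i$ that is congruent, entry by entry, to the product of the input matrices. Its running time is $Y^{O(D)}$.
\end{theorem}

\begin{IEEEproof}
We use induction on $i$, the case $i=0$ being trivial.

\emph{Correctness.} By induction $G_l\equiv R_l$, so $C_l$ is common. Expanding $\prod_l(C_l+R_l)$ proves~\eqref{eq:invariant} for $b=k$.

In Step~3 the modified segment has product $PG^{(l)}$. Its entries are short forms, because $P$ does not depend on $u$. By induction, $E_l$ is a short form with
\[
E_l\equiv PG_l+PR_l=PC_l .
\]
Hence Lemma~\ref{lem:majority} applies, and its conclusion may be multiplied by the common function $u^S$. In each resulting term we have $|U'|\le\lfloor b/2\rfloor$, and the factor that multiplies $C_{U'}$ has degree at most
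\[
|S|+2e(|U|-|U'|)\le2e(k-|U|)+2e(|U|-|U'|)=2e(k-|U'|).
\]
Thus every round preserves~\eqref{eq:invariant}. After $a+1$ rounds we have $b=0$, so $G_1\cdots G_k\equiv Q_\emptyset$ and $\deg Q_\emptyset\le2ek$.

The $(w_0,w_k)$ entry of the full product is the sum of $G_1\cdots G_k$ over $w_1,\ldots,w_{k-1}$. It is therefore congruent to the sum formed in Step~4, and Lemma~\ref{lem:halve} turns this sum into a congruent short form. All these identities hold pointwise, so different calls may use the same block of the key.

\emph{Levels.} Step~1 adds $D_{i-1}$ to the level. A product of at most $k$ short forms expands into at most $\nu$ products of coefficients, so Step~2 adds one by $(\ast)$.

In a round of Step~3, multiplying the first matrix by $P$ adds one, the recursive call adds $D_{i-1}$, and adding $PR_l$ adds one. All the calls in a round start from the same level. A coefficient of a new $Q_{U'}$ is a sum of products of at most $k+1\le2k$ coefficients. Such a product is specified by $U$, by $S$, by one term of each $E_l$, and by one of the two terms of $\kappa_{U'}+\kappa'_{U'}P$. Together with the old $Q_\emptyset$, there are at most $2^{k+1}\nu^2+1\le\nu^4$ of them. So collecting terms adds one more, and a round adds $D_{i-1}+3$ in all.

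Step~4 adds one for the sum of $W^{k-1}$ forms and $a$ for the applications of Lemma~\ref{lem:halve}. The total is
\[
D_{i-1}+1+(a+1)(D_{i-1}+3)+1+a=D_i .
\]
In particular, every recursive call and every use of Lemma~\ref{lem:halve} meets its hypothesis on levels.

\emph{Time.} A call makes at most $k+W^{k+1}(a+1)2^k\nu k\le Y$ recursive calls, so there are at most $Y^{h+1}$ calls in all. Apart from these, a call assembles $\poly(Y)$ circuits, each with at most $Y^{D+1}$ nodes, from copies of earlier circuits. The fields and the polynomials of Lemma~\ref{lem:spread} can be found by exhaustive search in time $\poly(\nu)$. Since $h\le D$, the total time is $Y^{O(D)}$.
\end{IEEEproof}

\subsection{Analysis of the Scheme}
\label{sec:analysis}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Choose $a=\lceil\sqrt{\log T\log\log T}\,\rceil$ and $h=\lceil(\log T)/a\rceil$. Then $k^h\ge T$, and by~\eqref{eq:param},
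\begin{equation}
\label{eq:exponent}
ekD=25(a+1)2^a(a+2)^{2h}=2^{O(\sqrt{\log T\log\log T})}.
\end{equation}
The user applies Construction~1 and keeps $\lambda=(u^S)_{|S|\le2e}$. This takes time $(2n)^{O(ekD)}$, and the queries are uniform by Proposition~\ref{prop:privacy}. They do not depend on $W$.

Given $\Pi$, both servers pad it with identity matrices to length $k^h$ and substitute the formal sum $u+q_0$ for $x$. The entries become short forms of level $0$. Both servers run $\mathsf{Reduce}_h$, which is deterministic and does not look at the queries. Let $R=\sum_{|S|\le2e}P_Su^S$ be the top left entry of the output. By Theorem~\ref{thm:reduce}, the function $f_\Pi(u+q_0)+R(q,u)$ is common. In Construction~1 we have $u+q_0=x$ and $q'_0=0$, so
\[
f_\Pi(x)+R(q,u)=f_\Pi(u)+R(q',u).
\]
The first server returns $A_1=f_\Pi(u)+R(q',u)$. The second returns $A_2=(P_S(q))_{|S|\le2e}$, for which it does not need $u$. Since $\langle\lambda,A_2\rangle=R(q,u)$, we get $f_\Pi(x)=A_1+\langle\lambda,A_2\rangle$. Constructing and evaluating the circuits takes time $Y^{O(D)}=(2nW)^{O(ekD)}$. By~\eqref{eq:exponent}, the stated time bounds hold when $c_0$ is large enough.

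For three servers we share $\lambda$ additively, in the standard way~\cite{CGKS}. The user picks a uniform vector $\lambda'$, and sends $(q,\lambda')$ to the second server and $(q,\lambda+\lambda')$ to the third. They return $\langle\lambda',A_2\rangle$ and $\langle\lambda+\lambda',A_2\rangle$.
\end{IEEEproof}

We now return to proximity retrieval. The answers are compressed by the usual method of sending a syndrome.

\begin{theorem}
\label{thm:ppr}
Suppose that, given a record $y$, a program of length at most $T$ and width $W$ that tests $d(x,y)\le r$ can be constructed in time $\poly(L,T,W)$, where $T\ge4$. Let $1\le\ell\le M$ and $\mu=\lceil\log(M+1)\rceil$. Then for some $\Lambda=(2LW)^{O(K(T))}$ there are PPR schemes with perfect privacy and list size $\ell$ whose download is at most
\begin{itemize}
\item $\Lambda\ell\mu$ bits with two servers, and
\item $3\ell\mu$ bits with three servers.
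\end{itemize}
In both schemes the upload is at most $\Lambda$ bits, each server runs in time $\Lambda M\poly(\mu)$, and the user runs in time $\Lambda\poly(\ell,\mu)$.
\end{theorem}

\begin{IEEEproof}
Choose distinct nonzero $\xi_1,\ldots,\xi_M\in\F_{2^\mu}$. For $z\in\F_2^M$, let $\syn(z)$ consist of the $\ell$ sums $\sum_mz_m\xi_m^{\,i}$ with $i=1,3,\ldots,2\ell-1$. This is the syndrome map of a shortened BCH code. It is $\F_2$-linear, and a vector of weight at most $\ell$ can be recovered from its syndrome in time $\poly(\ell,\mu)$~\cite{MS}. The sums are coefficients of the power series $\sum_mz_m/(1-\xi_mZ)$. Adding these fractions along a balanced tree with fast polynomial arithmetic computes $\syn(z)$ in time $M\poly(\mu)$.

The user sends the queries of Theorem~\ref{thm:main} once, with $n=L$. Each server computes its answer for the program of every record, and arranges these answers as the rows of a matrix. It returns the syndrome of each column. The indicator vector of $I(x,r)$ is a linear combination of the columns, with coefficients known to the user. The same combination of the syndromes is the syndrome of this vector, which the user decodes. Finally, $\log T\le K(T)$, so the time to construct a program is absorbed in $\Lambda$.
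\end{IEEEproof}

\begin{corollary}
\label{cor:hamming}
There is a constant $c>0$ for which the following holds. Suppose that
\[
\log L\le c\,\frac{(\log\log M)^2}{\log\log\log M},
\]
as is the case for large $M$ when $L$ is polylogarithmic in $M$. Then for all $r$ and $\ell$, the Hamming space $\F_2^L$ has a two-server PPR scheme with perfect privacy, list size $\ell$, upload $M^{o(1)}$, download $\ell M^{o(1)}$, and server time $M^{1+o(1)}$. With three servers the download is $3\ell\lceil\log(M+1)\rceil$ bits.
\end{corollary}

\begin{IEEEproof}
By Example~\ref{ex:hamming} we may take $T=\max\{L+1,4\}$ and $W\le L+1$. For large $M$ we have $\log K(T)=O(\sqrt c\,\log\log M)$. If $c$ is small enough, then $K(T)\le\sqrt{\log M}$, and so $\log\Lambda=O(\sqrt{\log M}\log L)=o(\log M)$.
\end{IEEEproof}

These parameters leave little room for improvement. With $r=0$, $\ell=1$, and records $x_m=(m,b_m)$, a search for $(m,1)$ retrieves the bit $b_m$. Hence one server would need $\Omega(M)$ bits of communication~\cite{CGKS}, and without preprocessing the servers must together read $\Omega(M)$ bits~\cite{BIM}. For $r<L$, every set of $\ell$ indices is a possible result, so any scheme downloads at least $\log\binom{M}{\ell}$ bits. When $\ell=M^{o(1)}$, the three-server scheme is within a factor $3+o(1)$ of this bound.

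\section{Generalizations to Other Metrics and to Circuits}
\label{sec:other}

The metric enters Theorem~\ref{thm:ppr} only through its programs, and the proof applies to any relation between the query and a record.

\begin{corollary}
\label{cor:metrics}
Fix $\epsilon\in(0,1)$, and let $L$ be polylogarithmic in $M$. The conclusions of Corollary~\ref{cor:hamming} hold with the condition $d_H(x,y)\le r$ replaced by any predicate of $x,y\in\{0,1\}^L$ that a Turing machine decides in time polylogarithmic in $M$ and work space $O(\log^{1-\epsilon}M)$.
\end{corollary}

\begin{IEEEproof}
For fixed $y$, the configurations of the machine form a deterministic branching program in $x$, with $T$ polylogarithmic in $M$ and $\log W=O(\log^{1-\epsilon}M)$. Then $K(T)=(\log M)^{o(1)}$, and hence $\Lambda=M^{o(1)}$.
\end{IEEEproof}

This covers the $q$-ary Hamming and Johnson schemes considered in~\cite{ZYE}. It also covers the Lee, $\ell_1$, and Euclidean distances on integer vectors, and partial match queries. All of these can be tested in space $O(\log L)$. The radius can be hidden as well, by making it part of the user's input.

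Our last application is to secure computation. A Boolean circuit of fan-in two is \emph{layered} if its inputs form the first layer, its outputs form the last, and every wire joins consecutive layers. In the \emph{correlated randomness model}, a dealer who knows the circuit but not the inputs gives each party a random string in advance. Couteau~\cite{Cou} evaluates layered circuits of size $s$ in this model with polynomial computation and with communication $O(s/\log\log s)$, apart from inputs and outputs. His protocol tolerates any number of corruptions. It stores truth tables of subcircuits, which limits their depth to about $\log\log s$. We keep his outline and replace the tables by Theorem~\ref{thm:main}.

\begin{corollary}
\label{cor:mpc}
In the correlated randomness model, three parties can evaluate a layered circuit with $s$ nodes, of which $m$ are inputs or outputs, with perfect security against one semi-honest party and with communication
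\[
O\!\left(m+\frac{s\log\log\log s}{(\log\log s)^2}\right).
\]
The computation and the amount of correlated randomness are $s^{1+o(1)}$.
\end{corollary}

\begin{IEEEproof}
Let $\delta=\lfloor c(\log\log s)^2/\log\log\log s\rfloor$ for a small constant $c>0$, and assume that $s$ is large. For some residue class modulo $\delta$, the layers in this class contain at most $s/\delta$ nodes. Mark these nodes, the inputs, and the outputs.

The value $y_g$ of a marked node $g$ that is not an input is given by a formula $\phi_g$ of depth at most $\delta$ in at most $2^\delta$ earlier marked nodes. By Barrington's theorem~\cite{Bar}, such a formula has an efficiently constructible branching program of width $5$ and length $T=2^{O(\delta)}$. For small $c$ we have $K(T)\le\sqrt{\log s}$, so the three-server scheme of Theorem~\ref{thm:main} handles it in time $s^{o(1)}$.

The dealer picks an independent uniform mask $z_g\in\F_2$ for each marked node, except that $z_g=0$ for outputs. The mask of an input is given to its owner. For each other marked node $g$, the parties receive fresh additive shares of $z_g$. They also receive fresh queries, one each, for the vector $z$ of the masks of the arguments of $\phi_g$.

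The parties compute $y_g+z_g$ for the marked nodes in order. For an input, its owner announces this bit. For any other node they already know the vector $\hat y$ of masked arguments. Each party computes its answer for the function $z\mapsto\phi_g(\hat y+z)$, adds its share of $z_g$, and announces the result. The three bits sum to $y_g+z_g$. The communication is $O(m+s/\delta)$.

Fix one party. Its queries are uniform whatever the masks and the shares are. The other parties' input announcements are uniform. For a marked node $g$ that is neither an input nor an output, the two shares of $z_g$ that the party does not hold are uniform. They are also independent of its own randomness, of the earlier messages, and of the answers for $g$. Hence the two bits it receives for $g$ are uniform. For an output, they are uniform subject to the three bits summing to $y_g$. The party's view can therefore be sampled from its inputs and the outputs.
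\end{IEEEproof}

\section{Conclusion and Future Research}
\label{sec:conclude}

For records of polylogarithmic length, proximity retrieval requires no asymptotic trade-off between privacy, search radius, and the number of servers. Two servers give perfect privacy for every radius, with almost linear work and subpolynomial communication per match. The same is true for every search computable in logarithmic space.

The results are asymptotic, and the factor $M^{o(1)}$ is far too large for practical use. The main open problem is to lower the exponent $K(T)$ to a power of $\log T$, which would give quasi-polynomial time for all programs of polynomial size. We did not achieve this. The obstacle is that Construction~2 makes $a+2$ recursive calls in sequence in order to shorten the program by a factor of $2^a$. It is also open whether similar time bounds hold for general polynomial-size circuits, or against $t$ colluding servers out of $t+1$.

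\end{document}
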